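# Real Rank Zero, Riesz Interpolation, and the $K$-Theory of Simple $C^*$-Algebras

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Real rank zero is the noncommutative form of total disconnectedness. Zhang showed in 1990 that the projections of a $C^*$-algebra of real rank zero have the Riesz decomposition property. Goodearl showed in 1996, by nonsimple examples, that this property need not pass to the ordered group $K_0$. This paper settles the simple case. There is a simple, separable, unital, quasidiagonal $C^*$-algebra of real rank zero, with a unique tracial state and with $K_0\cong\mathbb Q$, whose ordered $K_0$-group does not have Riesz interpolation.

Sections 1–3 study projective modules over two universal extensions of a $C^*$-algebra. Sections 4 and 5 use them to construct simple algebras of real rank zero in which $K_0$ is a prescribed noncyclic subgroup of $\mathbb Q$ and the projections of integer class form a prescribed monoid. Section 6 deduces the failure of interpolation.

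## Introduction

### Real Rank Zero and Riesz Groups

A unital $C^*$-algebra $A$ has *real rank zero* if its invertible self-adjoint elements are dense in its self-adjoint part **[BP91]**. The Murray–von Neumann classes of projections in matrices over $A$ form a commutative monoid $V(A)$ with Grothendieck group $K_0(A)$. If $A$ is stably finite, then the image $K_0(A)^+$ of $V(A)$ is the positive cone of a partial order.

A partially ordered abelian group has *Riesz interpolation* if, whenever $x_1,x_2\le y_1,y_2$, there is an element $g$ such that
$$x_1,x_2\le g\le y_1,y_2 .$$
Equivalently, each equation $a_1+a_2=b_1+b_2$ in the positive cone has a *refinement*, which consists of positive elements $c_{ij}$ with
$$a_i=c_{i1}+c_{i2}\quad\text{and}\quad b_j=c_{1j}+c_{2j}.$$

If $A$ has real rank zero, then every such equation in $V(A)$ has a refinement **[Zha90, AGOP98]**. So $K_0(A)$ has interpolation if, in addition, $V(A)$ is cancellative. We consider the following question about the range of the Elliott invariant.

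> Does $K_0(A)$ have Riesz interpolation for every simple, stably finite $C^*$-algebra $A$ of real rank zero?

### Purpose

We show that the answer is no, already for groups of rank one.

**Rank One Realization:** Suppose $N$ is a commutative monoid, graded by the nonnegative integers, with finitely many elements in each degree and exactly one in degree $0$ and in each large degree. Suppose $\Delta\subseteq\mathbb Q$ is a noncyclic subgroup containing $\mathbb Z$. Theorem 5.2 constructs a simple, quasidiagonal $C^*$-algebra $A$ of real rank zero, with a unique tracial state, such that
$$K_0(A)=\Delta\quad\text{and}\quad\{x\in V(A): [x]\in\mathbb Z\}\cong N .$$

**Failure of Interpolation:** Theorem 6.1 gives such an algebra in which $0,1\le 3,4$, but no element $g\in K_0(A)$ satisfies $0,1\le g\le 3,4$. More generally, Corollary 6.2 realizes any numerical semigroup as $K_0(A)^+\cap\mathbb Z$ while preserving any finite set of its unrefinable equations.

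**Exchange Rings:** Corollary 6.3 answers the same question for simple exchange rings.

We do not claim that these algebras are nuclear or exact, and we do not treat von Neumann regular rings. See Appendix A.

### Related Literature

Moncasi **[Mon85]** constructed a regular ring whose $K_0$ is not a Riesz group, and Goodearl **[Goo96]** constructed stably finite $C^*$-algebras of real rank zero with the same defect. These examples are not simple. Pardo **[Par98]** showed that an approximate form of refinement survives in $K_0$ of an exchange ring. Without real rank zero, there are simple examples; see **[Phi04]**.

A simple counterexample cannot have cancellation. A simple, stably finite algebra of real rank zero without cancellation was constructed only recently, in **[SR26]**. Our question asks for more. The absence of an interpolant concerns every element of $K_0$, so keeping a few given projections inequivalent is not enough. We need to know *all* the projections in certain $K_0$-classes. The sources of our techniques are listed in Section 7.

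### Organization

Section 1 defines two kinds of extensions. One adjoins an isomorphism, and the other adjoins a projection that separates the spectrum of a self-adjoint element. Section 2 reduces maps over these extensions to linear pencils, and Section 3 draws the consequences for $V$ and $K_0$. Section 4 shows that the extensions can be kept residually finite dimensional. Sections 5 and 6 contain the main results.

**Reading Guide.**

1. Read Definition 1.4 and the statements of Theorems 3.1 and 3.2, Lemma 4.2, and Proposition 4.4.
2. Read Sections 5 and 6.
3. Return to Sections 2–4 for the proofs.

## 1. Modules and Elementary Extensions

**Convention 1.1.** The $C^*$-algebras $A$, $B$, and $C$ below are nonzero, separable, and unital. Homomorphisms and representations are unital unless stated otherwise. We use Bott periodicity and the continuity of $V$ and $K_0$ under inductive limits **[Bla98]**. ◇

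**Definition 1.2.** Suppose $A$ is a $C^*$-algebra.

- An *$A$-module* is a Hilbert module $X=eA^k$, with $e\in M_k(A)$ a projection. We identify $V(A)$ with the monoid of isomorphism classes of $A$-modules.
- For an inclusion $A\subseteq B$, we write $X_B=eB^k$, and similarly for maps. For a representation $\pi$ on $\mathcal H$, we write $X_\pi=\pi(e)\mathcal H^k$.
- A module map $T$ is *split* if it has a left inverse or, equivalently, if $T^*T$ is invertible. ◇

**Lemma 1.3.** *The split maps between two modules form an open set, on which the isomorphism class of the cokernel is locally constant. If $A\subseteq B$, then an $A$-module map $T$ is split, or invertible, if and only if $T_B$ is so.*

*Proof.* The cokernel is isomorphic to the range of the projection $1-T(T^*T)^{-1}T^*$, which depends continuously on $T$. The second assertion is spectral permanence for $T^*T$ and $TT^*$. ∎

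**Definition 1.4.** An *elementary extension* $B$ of $A$ is a universal $C^*$-algebra of one of the following two kinds. Each comes with $A$-modules $E$ and $F$ and a direct summand $\Gamma\subseteq E_B\oplus F_B$, called its *graph*.

**Unitary extension:** Suppose $E=eA^k$ and $F=fA^k$ are nonzero. Then $B$ is generated by $A$ and the entries of a $k\times k$ matrix $u$, subject to $u^*u=e$ and $uu^*=f$. Its graph is
$$\Gamma=\{(\xi,u\xi):\xi\in E_B\}.$$

**Cut extension:** Suppose $h\in A$ is self-adjoint and $\delta>0$. Put
$$a=(h-\delta)_+\quad\text{and}\quad b=(-h-\delta)_+ .$$
Then $B$ is generated by $A$ and a projection $p$, subject to $pa=a$ and $pb=0$. In this case $E=F=A$, and
$$\Gamma=pB\oplus(1-p)B .$$

The *letters* are $u$ and $u^*$ in the first case and $p$ in the second. A map $X_B\to Y_B$ is *polynomial* if it is a finite sum of composites of letters and $A$-module maps.

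We define $\overline V$ as the quotient of $V(A)$ by the congruence generated by $[E]=[F]$. For a cut extension, $\overline V=V(A)$. ◇

**Explanation 1.5.** Consider Definition 1.4.

1. A representation of $B$ is a representation $\pi$ of $A$ together with a unitary $E_\pi\to F_\pi$, respectively a projection $p$ with $p\pi(a)=\pi(a)$ and $p\pi(b)=0$.
2. The map $A\to B$ is injective. For a unitary extension, take a countably infinite multiple of a faithful separable representation. For a cut extension, take a faithful representation and a spectral projection of $h$.
3. Polynomial maps are dense among all maps $X_B\to Y_B$, because each entry of $u$ is a composite of $u$ with two $A$-module maps.
4. In a cut extension, the self-adjoint element
$$h'=(a+\delta p)-\big(b+\delta(1-p)\big)$$
is invertible and satisfies $\|h-h'\|\le2\delta$. ◇

## 2. Linear Pencils and Certificates

In this section and the next, $B$ is a fixed elementary extension of $A$.

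**Motivation 2.1.** There is usually no homomorphism from $B$ back to $A$, so we cannot substitute an element of $A$ for the new letter. Instead, we rewrite a polynomial map as the restriction of an $A$-module map to $n$ copies of the graph. We then deform these $n$ copies, jointly, to a submodule defined over $A$. A scalar $n\times n$ matrix, called a certificate, directs the deformation. The certificates form a convex set, which makes the outcome independent of choices. ◇

**Definition 2.2.** A *pencil* is an $A$-module map
$$\Phi:X\oplus E^n\oplus F^n\longrightarrow W$$
with $n\ge0$. We write $\Phi^\Gamma:X_B\oplus\Gamma^n\to W_B$ for the restriction of $\Phi_B$. The pencil is *split*, or *invertible*, if $\Phi^\Gamma$ is so. ◇

**Lemma 2.3** (Linearization)**.** *Suppose $T:Z_B\to Y_B$ is polynomial. Then there are $A$-module maps*
$$i:Y\to W,\qquad j:Z\to W,\qquad \Psi:E^n\oplus F^n\to W$$
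*such that the pencil $(i,\Psi)$ is invertible and, for some $B$-module map $S$,*
$$(j,\Psi)^\Gamma=(i,\Psi)^\Gamma\begin{pmatrix}T&0\\ S&1\end{pmatrix}.\tag{2.4}$$
*In particular, if $T$ is split, then so is the pencil $(j,\Psi)$, and $\operatorname{coker}(j,\Psi)^\Gamma\cong\operatorname{coker}T$.*

*Proof.* Call $(W,i,\Psi)$ a *frame* if the pencil $(i,\Psi)$ is invertible. A frame determines a map $r:W_B\to Y_B$ with $ri_B=1$ and kernel $\Psi_B(\Gamma^n)$. Say that the frame *represents* $T$ if $T=rj_B$ for some $A$-module map $j$. This is equivalent to (2.4).

The frame with $W=Y$ and $n=0$ represents all $A$-module maps into $Y$. The maps represented by one frame are closed under sums and under precomposition with $A$-module maps.

Suppose a frame represents $T'=ry_B$. We enlarge $W$ by one summand and extend $\Psi$ to one more copy of $E\oplus F$, as follows.

| map to represent | new module | value on the new $(\xi,\eta)\in E\oplus F$ |
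|---|---|---|
| $T'u$ | $W\oplus E$ | $(-y\eta,\ \xi)$ |
| $T'u^*$ | $W\oplus F$ | $(-y\xi,\ \eta)$ |
| $T'p$ | $W\oplus A$ | $(-y\xi,\ \xi+\eta)$ |

In each row, the second coordinate maps $\Gamma$ isomorphically onto the new summand. So the enlarged pencil is block triangular and invertible. The new map $r$ agrees with the old one on $W_B$, and on the new summand it equals the map in the first column. Therefore, the enlarged frame represents that map and everything represented before. Finitely many enlargements represent $T$. ∎

**Definition 2.5.** A *multiplier* is a self-adjoint endomorphism $\Omega$ of $X\oplus E^n\oplus F^n$ of the following form.

- For a unitary extension, $\Omega=0\oplus H\oplus(-H)$ with $H\in M_n(\mathbb C)$ Hermitian.
- For a cut extension,
$$\Omega=0\oplus\begin{pmatrix}c\,b^2&G^*\\ G&c\,a^2\end{pmatrix}$$
with $G\in M_n(\mathbb C)$ and $c\in\mathbb R$.

A *certificate* for a pencil $\Phi$ is a multiplier $\Omega$ such that $\Phi^*\Phi+\Omega$ is positive and invertible. ◇

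**Explanation 2.6.** Consider Definition 2.5.

1. The multipliers form a finite dimensional real vector space. The certificates for $\Phi$ form an open convex subset.
2. Scalar matrices act on the index $1,\dots,n$, while $a$, $b$, $p$, and $u$ act diagonally. The two actions commute.
3. For a cut extension, consider any open convex set of multipliers. Those with $G$ invertible form a dense, path connected subset. Indeed, for invertible $G_0$ and $G_1$, the polynomial $\det(G_0+z(G_1-G_0))$ has finitely many zeros. A path from $0$ to $1$ in $\mathbb C$, arbitrarily close to $[0,1]$, avoids them. ◇

**Lemma 2.7.** *Every split pencil has a certificate.*

*Proof.* Suppose $\Phi$ has no certificate, and let $D\neq0$ be its domain. The affine space of all $\Phi^*\Phi+\Omega$ misses the open convex cone of positive invertible elements of $\operatorname{End}_A(D)$. By the Hahn–Banach Theorem, there is a state $\omega$ on $\operatorname{End}_A(D)$ that is nonpositive on this affine space. So $\omega$ vanishes on every multiplier and on $\Phi^*\Phi$.

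The algebra $\operatorname{End}_A(D)$ is a corner of a matrix algebra over $A$. So $\omega$ is the vector state of a unit vector
$$\zeta=(x,\xi_1,\dots,\xi_n,\eta_1,\dots,\eta_n)\in D_\pi$$
for some representation $\pi$ of $A$ on a separable space $\mathcal H$. We have $\Phi_\pi\zeta=0$.

For a unitary extension, the vanishing of $\omega$ on multipliers says that
$$\langle\xi_i,\xi_j\rangle=\langle\eta_i,\eta_j\rangle\quad\text{for all } i,j .$$
After adding a countably infinite multiple of a faithful separable representation, both $E_\pi$ and $F_\pi$ are separable and infinite dimensional. Then $\xi_i\mapsto\eta_i$ extends to a unitary $E_\pi\to F_\pi$.

For a cut extension, it says that
$$\langle\xi_i,\eta_j\rangle=0,\qquad\pi(b)\xi_i=0,\qquad\pi(a)\eta_j=0 .$$
Let $p$ be the projection onto the closed span of $\pi(a)\mathcal H$ and the $\xi_i$. This span is orthogonal to $\pi(b)\mathcal H$ and to the $\eta_j$.

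In both cases we obtain a representation of $B$ in which $\zeta$ is a nonzero vector in the kernel of $\Phi^\Gamma$. So $\Phi$ is not split. ∎

**Definition 2.8.** Suppose $\Phi$ is a split pencil. A *datum* for $\Phi$ is the following choice. It determines an $A$-submodule $\Lambda\subseteq E^n\oplus F^n$ and maps $\iota_t:E_B^n\to E_B^n\oplus F_B^n$ for $0\le t\le1$.

**Unitary extension:** Choose a certificate $H$ and a projection $P\in M_n(\mathbb C)$ that is *adapted* to $H$. This means that $P$ commutes with $H$ and that $HP\le0\le HP^\perp$, where $P^\perp=1-P$. Put
$$\Lambda=PE^n\oplus P^\perp F^n,\qquad \iota_t(\xi)=\big((P+tP^\perp)\xi,\ u(tP+P^\perp)\xi\big).$$

**Cut extension:** Choose a certificate $(G,c)$ with $G$ invertible. Let $k_0=\kappa(h)$, where $\kappa$ is the continuous function that is $0$ on $(-\infty,-\delta]$, is $1$ on $[\delta,\infty)$, and is linear in between. Put
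$$k_t=(1-t)k_0+tp,\qquad\iota_t(\xi)=\big(k_t\xi,\ -(1-k_t)G\xi\big).$$
The map $\iota_0$ is defined over $A$, and $\Lambda=\iota_0(A^n)$.

In both cases, the *specialization* $\Phi^\Lambda:X\oplus\Lambda\to W$ is the restriction of $\Phi$. ◇

**Lemma 2.9.** *For each datum, the maps $\Phi_B(1\oplus\iota_t)$ are split for $0\le t\le1$. Moreover, $\Phi^\Lambda$ is split, and*
$$(\operatorname{coker}\Phi^\Lambda)_B\cong\operatorname{coker}\Phi^\Gamma .$$
*If $\Phi$ is an invertible pencil, then all of these maps are invertible.*

*Proof.* For a unitary extension, $\iota_t^*\iota_t=1+t^2$, and
$$\iota_t^*\Omega\iota_t=(1-t^2)(HP-HP^\perp)\le0 .$$
For a cut extension, $(\xi,\eta)\mapsto\xi-G^{-1}\eta$ is a left inverse of $\iota_t$. Since $0\le k_t\le1$ and $bk_t=0=a(1-k_t)$, we have
$$\iota_t^*\Omega\iota_t=-2\,G^*G\,k_t(1-k_t)\le0 .$$
In both cases $\iota=1\oplus\iota_t$ is split. If $\Phi^*\Phi+\Omega\ge\varepsilon>0$, then
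$$\iota^*\Phi_B^*\Phi_B\iota\ \ge\ \varepsilon\,\iota^*\iota-\iota^*\Omega\iota\ \ge\ \varepsilon\,\iota^*\iota .$$
So $\Phi_B\iota$ is split. The range of $\iota_0$ is $\Lambda_B$, and the range of $\iota_1$ is $\Gamma^n$. Lemma 1.3 gives the remaining assertions. ∎

**Lemma 2.10.** *For a split pencil $\Phi$, the class*
$$\mu(\Phi)=[\operatorname{coker}\Phi^\Lambda]\in\overline V$$
*does not depend on the datum.*

*Proof.* For a cut extension, this follows from Explanation 2.6 (3) and Lemma 1.3.

For a unitary extension, first fix $H$, and let $P_{<0}$, $P_{\le0}$, and $P_{\ge0}$ be its spectral projections. The multiplier is nonpositive on
$$X\oplus P_{\le0}E^n\oplus P_{\ge0}F^n .$$
So the restriction of $\Phi$ to this module is split. Call its cokernel $Z$. An adapted projection satisfies $P_{<0}\le P\le P_{\le0}$. The displayed module is the direct sum of $X\oplus\Lambda$, $(P_{\le0}-P)E^n$, and $(P-P_{<0})F^n$. Therefore,
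$$\operatorname{coker}\Phi^\Lambda\cong Z\oplus E^r\oplus F^s\quad\text{with}\quad r+s=\dim\ker H .\tag{2.11}$$
Its class $\mu(H)\in\overline V$ does not depend on $P$.

Next suppose certificates $H_m$ converge to a certificate $H$, and choose $P_m$ adapted to $H_m$. Along a subsequence, $P_m$ converges to a projection $P$, which is adapted to $H$. Then $P_m=g_mPg_m^*$ for large $m$, with scalar unitaries $g_m\to1$. Applying Lemma 1.3 to the restrictions of $\Phi(1\oplus g_m\oplus g_m)$ to $X\oplus PE^n\oplus P^\perp F^n$, we get $\mu(H_m)=\mu(H)$ for large $m$ in the subsequence. It follows that $\mu$ is locally constant on the convex set of certificates, so it is constant. ∎

## 3. Projective Modules over Elementary Extensions

The first result says that an elementary extension creates no new module in an old $K_0$-class, and no unintended isomorphism.

**Theorem 3.1.** *The induced map $\overline V\to V(B)$ is injective. Its image consists of all elements whose $K_0$-class lies in the image of $K_0(A)$.*

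*Proof.* For injectivity, suppose $T:Z_B\to Y_B$ is an isomorphism. We may assume that $T$ is polynomial. Lemma 2.3 gives two invertible pencils $(i,\Psi)$ and $(j,\Psi)$. In particular, $\Psi$ is a split pencil.

A certificate for $(j,\Psi)$ compresses to a certificate for $\Psi$. So a datum for $(j,\Psi)$ is also a datum for $\Psi$. By Lemma 2.9, the map
$$(j,\Psi^\Lambda):Z\oplus\Lambda\longrightarrow W$$
is invertible, so $\mu(\Psi)=[Z]$. The same argument with $(i,\Psi)$ gives $\mu(\Psi)=[Y]$. By Lemma 2.10, $[Z]=[Y]$ in $\overline V$.

Now suppose the class of a $B$-module $M$ lies in the image of $K_0(A)$. Then $M\oplus Z_B\cong Y_B$ for some $A$-modules $Y$ and $Z$. So $M$ is the cokernel of a split map $Z_B\to Y_B$, which may be taken to be polynomial by Lemma 1.3. By Lemmas 2.3 and 2.9, $M\cong(\operatorname{coker}\Phi^\Lambda)_B$ for a split pencil $\Phi$. ∎

**Theorem 3.2.** *The following statements hold.*

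1. *For a unitary extension, $K_0(A)\to K_0(B)$ is surjective. Consequently, $V(B)\cong\overline V$.*
2. *For a cut extension, $K_0(B)$ is generated by $[p]$ and the image of $K_0(A)$.*

*Proof.* For a loop $(U_z)_{z\in\mathbb T}$ of isomorphisms between two fixed $B$-modules, let
$$\beta(U)\in\pi_1(GL_\infty(B))\cong K_0(B)$$
be the class of the loop $U_1^{-1}U_z$. It is invariant under free homotopy, additive under composition, and natural in the algebra. For a projection $q$, we have $\beta(1+(z-1)q)=[q]$.

*A loop of pencils.* Fix a projection $q\in M_k(B)$ and a polynomial $q_0$ with $\|q-q_0\|<1/2$. Then $T_z=1+(z-1)q_0$ is a loop of invertible maps with $\beta(T)=[q]$. Apply Lemma 2.3 to $q_0$, and put
$$\Phi_z=\big(i+(z-1)j,\ \Psi\big).$$
Equation (2.4) holds for $\Phi_z$ with $T_z$ in place of $T$ and $(z-1)S$ in place of $S$. So each $\Phi_z$ is an invertible pencil, and $\beta(\Phi^\Gamma)=[q]$.

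*A loop of data.* A certificate for $\Phi_z$ remains one for nearby $z$. By Lemma 2.7 and compactness, we can subdivide $\mathbb T$ into closed arcs and assign to each vertex a multiplier that is a certificate on both adjacent arcs. The multipliers that are certificates on an entire closed arc form an open convex set. Joining the chosen multipliers within these sets gives a continuous loop of certificates.

For a cut extension, Explanation 2.6 (3) lets us keep every $G_z$ invertible. For a unitary extension, every $H_z$ is invertible by (2.11), because the cokernel there is zero while $E$ and $F$ are not. So the adapted projection $P_z$ is unique and continuous in $z$.

In both cases, Lemma 2.9 gives a homotopy of loops of isomorphisms
$$U_{t,z}=(\Phi_z)_B(1\oplus\iota_{t,z}).$$

*Unitary extension.* The map $\iota_{1,z}$ does not depend on $z$, so $\beta(U_{1,\bullet})=[q]$. Complex vector bundles on the circle are trivial, so $P_z=g_zP_1g_z^*$ for a loop of scalar unitaries $g_z$. Then
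$$\iota_{0,z}=(g_z\oplus g_z)\,\iota_{0,1}\,g_z^* .$$
Let $\Lambda$ be the submodule determined by $P_1$. The loop $U_{0,\bullet}$ is the composite of

- the loop $1\oplus g_z^*$,
- the constant isomorphism $1\oplus\iota_{0,1}$ onto $X_B\oplus\Lambda_B$, and
- the loop of isomorphisms $\Phi_z(1\oplus g_z\oplus g_z)$ restricted to $X\oplus\Lambda$.

The first and the last are defined over $A$. So $[q]$ lies in the image of $K_0(A)$. The assertion about $V(B)$ now follows from Theorem 3.1.

*Cut extension.* The loop $U_{0,\bullet}$ is defined over $A$. The loop $\iota_{1,z}$ is $p+(1-p)G_z$ followed by a constant isomorphism onto $\Gamma^n$. So
$$\beta(U_{1,\bullet})=[q]+m[1-p],$$
where $m$ is the winding number of $\det G_z$. This class lies in the image of $K_0(A)$, which proves (2). ∎

## 4. Finite Dimensional Representations

A $C^*$-algebra is *residually finite dimensional*, or RFD, if its finite dimensional representations separate its elements. We use the following result of Exel and Loring **[EL92**, Theorem 2.4**]**.

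**Theorem 4.1.** *Suppose $A$ is RFD and $\pi$ is a representation of $A$ on $\mathcal H$. Then there is a net of possibly nonunital representations $\pi_\alpha$ on $\mathcal H$, with each $\pi_\alpha(1)$ of finite rank, such that $\pi_\alpha(x)\to\pi(x)$ strongly for each $x\in A$.*

**Lemma 4.2.** *Suppose $A$ is RFD and $h\in A$ is self-adjoint. For all but countably many $\delta>0$, the cut extension $B_\delta$ determined by $h$ and $\delta$ is RFD.*

*Proof.* Each $B_\delta$ is a quotient of the universal $C^*$-algebra generated by $A$ and a projection. For $y$ in that algebra, let $\|y\|_\delta$ be its norm in $B_\delta$, and let $|y|_\delta$ be the supremum of its norms in the finite dimensional representations of $B_\delta$. The relations weaken as $\delta$ grows, so $|y|_\delta$ is nondecreasing in $\delta$. We claim that
$$\|y\|_\delta\le|y|_{\delta'}\quad\text{for}\quad\delta<\delta' .$$
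Granting this, the two seminorms agree whenever $\delta$ is a point of continuity of $|y|_\bullet$ for every $y$ in a countable dense set. This excludes only countably many $\delta$.

To prove the claim, let $(\pi,p)$ be a representation of $B_\delta$, and take $\pi_\alpha$ as in Theorem 4.1. Choose continuous functions $f,g:\mathbb R\to[0,1]$ such that

- $f=0$ on $(-\infty,\delta]$ and $f=1$ on $[\delta',\infty)$,
- $g=0$ on $(-\infty,-\delta']$, and
- $f+g^2=1$ on $[-\delta,\infty)$.

Put
$$k_\alpha=\pi_\alpha(f(h))+\pi_\alpha(g(h))\,p\,\pi_\alpha(g(h)).$$
Then $0\le k_\alpha\le\pi_\alpha(1)$. Moreover, $k_\alpha$ is the identity on the range of $\pi_\alpha((h-\delta')_+)$ and is zero on the range of $\pi_\alpha((-h-\delta')_+)$. Let $p_\alpha$ be its spectral projection for $[1/2,1]$. Then $(\pi_\alpha,p_\alpha)$ is a finite dimensional representation of $B_{\delta'}$ on $\pi_\alpha(1)\mathcal H$.

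Decompose $\mathcal H$ into the spectral subspaces of $\pi(h)$ for $(-\infty,-\delta)$, $[-\delta,\delta]$, and $(\delta,\infty)$. Then $p$ has the form $0\oplus p_0\oplus1$, so
$$\pi(f(h))+\pi(g(h))\,p\,\pi(g(h))=p .$$
Thus $k_\alpha\to p$ strongly. By the functional calculus,
$$\|(p_\alpha-k_\alpha)\xi\|\le2\|(k_\alpha-k_\alpha^2)\xi\|\longrightarrow0$$
for each $\xi\in\mathcal H$. So $(\pi_\alpha,p_\alpha)$ converges pointwise strongly to $(\pi,p)$, which proves the claim. ∎

**Definition 4.3.** Suppose $\rho:K_0(B)\to\mathbb Q$ is a homomorphism.

- A finite dimensional representation $\sigma$ of $B$ is *$\rho$-balanced* if there is a number $c>0$ such that $\dim X_\sigma=c\,\rho(X)$ for every $B$-module $X$.
- The homomorphism $\rho$ is *interior* if every finite dimensional representation of $B$ is contained in a $\rho$-balanced one. ◇

If $B$ is RFD and $\rho$ is interior, then $\rho(X)>0$ for every nonzero module $X$.

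**Proposition 4.4.** *Suppose $B$ is RFD and $\rho$ is interior. Suppose $\sim$ is a congruence on $V(B)$ such that $x\sim y$ implies $\rho(x)=\rho(y)$. Then there is an RFD algebra $C\supseteq B$ such that the inclusion induces an isomorphism $V(B)/{\sim}\cong V(C)$.*

*Proof.* Only $0$ is congruent to $0$, and $V(B)$ is countable. List representatives $(E_i,F_i)$ of all congruent pairs of nonzero classes. Adjoin unitaries $u_i:E_i\to F_i$ one at a time, and let $C$ be the inductive limit. By Theorem 3.2 (1) and continuity, $V(C)\cong V(B)/{\sim}$.

To see that $C$ is RFD, let $(\pi,(u_i))$ be a representation of $C$ on $\mathcal H$. Take $\pi_\alpha$ as in Theorem 4.1, and put $\mathcal H_\alpha=\pi_\alpha(1)\mathcal H$. The representation on $\mathcal H_\alpha$ is contained in a $\rho$-balanced representation $\sigma_\alpha$. Realize $\sigma_\alpha\oplus\sigma_\alpha$ on a space $\mathcal H_\alpha\oplus\mathcal L_\alpha$ with $\mathcal L_\alpha$ orthogonal to $\mathcal H$.

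Write $E_i=eB^k$ and $F_i=fB^k$. Extended by zero, the operator $\pi_\alpha(f)u_i\pi_\alpha(e)$ is a contraction
$$(E_i)_{\sigma_\alpha}\longrightarrow(F_i)_{\sigma_\alpha}$$
between spaces of the same finite dimension. So it is the upper left corner of a unitary $w_{i,\alpha}$ between their doubles. These unitaries extend $\sigma_\alpha\oplus\sigma_\alpha$ to a finite dimensional representation of $C$, which we extend by zero to $\mathcal H\oplus\mathcal L_\alpha$.

For $\xi\in\mathcal H^k$, the component of $w_{i,\alpha}\xi$ in $\mathcal H^k$ converges to $u_i\xi$, and
$$\|w_{i,\alpha}\xi\|=\|\pi_\alpha(e)\xi\|\longrightarrow\|u_i\xi\| .$$
Therefore, $\|w_{i,\alpha}\xi-u_i\xi\|\to0$. The same holds for the adjoints. By induction on word length, it holds for every $*$-polynomial in $B$ and the entries of the $u_i$, applied to a vector of $\mathcal H$. So the finite dimensional representations determine the norm of $C$. ∎

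## 5. The Rank One Realization Theorem

**Definition 5.1.** An *almost numerical monoid* is a commutative monoid $N$ with a homomorphism $\ell:N\to\mathbb Z_{\ge0}$, called the *degree*, such that

- every fiber of $\ell$ is finite,
- $\ell^{-1}(0)=\{0\}$, and
- for some integer $L\ge1$, the fiber $\ell^{-1}(n)$ has exactly one element for each $n\ge L$. ◇

Such a monoid is generated by its finitely many elements of degree less than $2L$. The degree identifies its Grothendieck group with $\mathbb Z$.

**Theorem 5.2** (Rank One Realization)**.** *Suppose $(N,\ell)$ is an almost numerical monoid, and $\Delta\subseteq\mathbb Q$ is a noncyclic subgroup containing $\mathbb Z$. Then there is a separable unital $C^*$-algebra $A$ with the following properties.*

1. *$A$ is simple, stably finite, and quasidiagonal. It has real rank zero and a unique tracial state.*
2. *There is a group isomorphism $\rho:K_0(A)\to\Delta$.*
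3. *There is a monoid isomorphism*
$$\nu:N\longrightarrow\{x\in V(A):\rho(x)\in\mathbb Z\}$$
*such that $\rho\nu=\ell$.*

For the rest of this section, we fix $N$, $\ell$, $L$, and $\Delta$.

**Definition 5.3.** A *stage* is a triple $(A,\rho,\nu)$ consisting of

- an RFD algebra $A$,
- an injective homomorphism $\rho:K_0(A)\to\Delta$ with cyclic image, and
- an isomorphism $\nu$ as in Theorem 5.2 (3).

A stage *extends* another if there is an inclusion of their algebras compatible with $\rho$ and $\nu$. ◇

In a stage, the image of $\rho$ contains $\mathbb Z$. Each element of $V(A)$ has a positive multiple in $\nu(N)$, so $\rho$ is strictly positive on nonzero modules. Since $K_0(A)$ is cyclic, every nonzero finite dimensional representation of $A$ is $\rho$-balanced.

**Motivation 5.4.** A cut extension adds a generator $[p]$ to $K_0$. To return to rank one, we must give it a rational value $t$, and then new modules acquire integer values. We choose $t$ well inside the range of values seen by finite dimensional representations, and with a very large denominator. Each new module of integer value then has value at least $L$. In that range, $N$ has one element in each degree, so we can identify all modules of the same value. ◇

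**Lemma 5.5.** *Suppose $(A,\rho,\nu)$ is a stage, $h\in A$ is self-adjoint and not invertible, $\varepsilon>0$, and $r\in\Delta$. Then there is an extension $(C,\rho',\nu')$ of this stage such that*

- *$h$ is within $\varepsilon$ of an invertible self-adjoint element of $C$, and*
- *$r$ lies in the image of $\rho'$.*

*Proof.* By Lemma 4.2, choose $\delta<\varepsilon/2$ such that the cut extension $B$ is RFD. By Explanation 1.5 (4), the first assertion holds in any algebra containing $B$.

*Two rank functions.* Since $0$ is in the spectrum of $h$ and $A$ is RFD, there is a finite dimensional representation $\sigma$ of $A$ in which $h$ has an eigenvalue in $(-\delta,\delta)$. Write $\dim X_\sigma=c\,\rho(X)$. Extend $\sigma$ to representations $\sigma_-$ and $\sigma_+$ of $B$ by sending $p$ to the spectral projections of $\sigma(h)$ for $(\delta,\infty)$ and $[-\delta,\infty)$, respectively. The homomorphisms
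$$\rho_\pm:K_0(B)\longrightarrow\mathbb Q,\qquad\rho_\pm(X)=c^{-1}\dim X_{\sigma_\pm}$$
extend $\rho$ and are nonnegative on $V(B)$. Their values $t_\pm=\rho_\pm[p]$ satisfy $t_-<t_+$.

By Theorem 3.2 (2), each $x\in K_0(B)$ has the form $y+k[p]$ with $y$ in the image of $K_0(A)$. The integer
$$k=k(x)=\frac{\rho_+(x)-\rho_-(x)}{t_+-t_-}$$
depends only on $x$.

*Choice of $t$.* Put $\gamma=(t_+-t_-)/3$, and let $\frac1d\mathbb Z$ be the image of $\rho$. Since $\Delta$ is not cyclic, there are arbitrarily large integers $m$ with
$$r\in\tfrac1{dm}\mathbb Z\subseteq\Delta .$$
By inclusion–exclusion, a real interval of length $\gamma dm$ contains at least
$$\gamma d\,\varphi(m)-2^{\omega(m)}$$
integers coprime to $m$. Here $\varphi$ is Euler's function, and $\omega(m)$ is the number of prime divisors of $m$. This quantity is positive for all large $m$. So we can choose $m$ as above and $t=j/(dm)$ such that
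$$m\gamma\ge L,\qquad\gcd(j,m)=1,\qquad t_-+\gamma\le t\le t_+-\gamma .$$
Define
$$\rho'=\rho_-+(t-t_-)\,k=\rho_+-(t_+-t)\,k .$$
It extends $\rho$, sends $[p]$ to $t$, and has image $\frac1{dm}\mathbb Z$. The two expressions for $\rho'$ show that
$$\rho'(x)\ge\gamma\,|k(x)|\quad\text{for}\quad x\in V(B).\tag{5.6}$$

*The homomorphism $\rho'$ is interior.* The dimension function of a nonzero finite dimensional representation $\tau$ of $B$ has the form $c'\rho'+sk$, with $c'>0$ and $s$ rational. The coefficient $s$ is positive for $\sigma_+$ and negative for $\sigma_-$. So some direct sum of positive multiples of $\tau$, $\sigma_+$, and $\sigma_-$ is $\rho'$-balanced.

*The next stage.* Define a congruence on $V(B)$ by
$$x\sim y\quad\text{if}\quad x=y\quad\text{or}\quad\rho'(x)=\rho'(y)\ge L .$$
Proposition 4.4 gives an RFD algebra $C\supseteq B$ with $V(C)=V(B)/{\sim}$. The homomorphism $\rho'$ descends to $K_0(C)$. It is injective there, because $\rho'(x)=\rho'(y)$ implies $x+z\sim y+z$ whenever $\rho'(z)\ge L$. Let $\nu'$ be the composite $N\to V(A)\to V(C)$.

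It remains to show that, for each integer $n\ge0$, the map $\nu'$ is a bijection from $\ell^{-1}(n)$ to the set of elements of $V(C)$ of value $n$. For $n\ge L$, both sets have one element.

For $n<L$, the congruence identifies nothing, so we may work in $V(B)$. Injectivity follows from Theorem 3.1. For surjectivity, suppose $x\in V(B)$ has $\rho'(x)=n$. Then $k(x)\,t\in\frac1d\mathbb Z$, so $m$ divides $k(x)$. By (5.6),
$$\gamma\,|k(x)|\le n<L\le m\gamma ,$$
so $k(x)=0$. By Theorem 3.1, $x$ comes from an element of $V(A)$ of value $n$, and hence from $N$. ∎

*Proof of Theorem 5.2.* *The first stage.* Choose nonzero generators $x_1,\dots,x_s$ of $N$. They determine a surjection from $V(\mathbb C^s)=\mathbb Z_{\ge0}^s$ onto $N$. Its composite with $\ell$ defines an interior homomorphism on $K_0(\mathbb C^s)$, because every $\ell(x_i)$ is positive. Proposition 4.4 gives an RFD algebra $A_0$ with $V(A_0)\cong N$. This is a stage.

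*The limit.* We construct an increasing sequence of stages $A_n$. As each one is constructed, choose a dense sequence in its self-adjoint part that contains $0$. By a diagonal enumeration, choose $h_n\in A_n$ so that every term of each of these sequences occurs infinitely often. Choose $r_n\in\Delta$ such that the groups $\mathbb Zr_n$ increase to $\Delta$.

If $h_n$ is invertible, put $A_{n+1}=A_n$. Otherwise, apply Lemma 5.5 with $h_n$, $2^{-n}$, and $r_n$. The second case occurs infinitely often. The inductive limit $A$ has real rank zero, and (2) and (3) hold by continuity of $K_0$ and $V$.

*Stable finiteness.* If $X\cong X\oplus Y$, then $\rho(Y)=0$. By (3), $Y=0$.

*Simplicity.* In a $C^*$-algebra of real rank zero, every closed ideal has an approximate unit of projections, and the projections span a dense subspace **[BP91**, Theorem 2.6**]**. So a nonzero closed ideal $I\subseteq A$ contains a nonzero projection $q$. For some $m\ge1$, both $m[q]$ and $m[1]$ lie in $\nu(N)$ and have positive degree. For large $n$, the integer $nm\,\rho[q]-m\,\rho[1]$ is at least $L$, so it is the degree of some $z\in N$. Then
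$$nm[q]=m[1]+\nu(z),$$
because the two sides have the same degree, which is at least $L$. Therefore, $1\in I$.

*Quasidiagonality.* An RFD algebra is quasidiagonal, and quasidiagonality passes to inductive limits with injective connecting maps **[BO08**, Section 7.1**]**.

*The trace.* Each $A_n$ has a tracial state. Extend these to states on $A$. Any weak$^*$ cluster point is a tracial state. Since $K_0(A)$ has rank one, every tracial state sends a projection $q$ to $\rho[q]/\rho[1]$. Since the projections span a dense subspace, the tracial state is unique. ∎

## 6. Failure of Riesz Interpolation

In this section, we identify $K_0(A)$ with $\Delta$ by means of $\rho$. We write $\preceq$ for the order defined by $K_0(A)^+$, to distinguish it from the usual order on $\mathbb Q$.

**Theorem 6.1.** *Suppose $\Delta\subseteq\mathbb Q$ is a noncyclic subgroup containing $\mathbb Z$. There is a simple, separable, unital, stably finite, quasidiagonal $C^*$-algebra $A$ of real rank zero, with a unique tracial state and with $K_0(A)=\Delta$, such that*
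$$0,1\preceq3,4,$$
*but no $g\in K_0(A)$ satisfies $0,1\preceq g\preceq3,4$. In particular, $K_0(A)$ does not have Riesz interpolation.*

*Proof.* Start with the free commutative monoid on a generator $x$ of degree $2$ and a generator $y$ of degree $3$. Identify two elements if they have the same degree and this degree is at least $7$. The quotient $N$ is an almost numerical monoid, whose elements of degree less than $7$ are as follows.

| degree | $0$ | $1$ | $2$ | $3$ | $4$ | $5$ | $6$ |
|---|---|---|---|---|---|---|---|
| elements | $0$ | none | $x$ | $y$ | $2x$ | $x+y$ | $3x\neq2y$ |

Let $A$ be given by Theorem 5.2, and identify $N$ with its image in $V(A)$. The classes $2$, $3$, and $4$ are positive, so $0,1\preceq3,4$.

Suppose $g$ is an interpolant. Choose $P,Q,R,S\in V(A)$ with classes $g$, $g-1$, $3-g$, and $4-g$, respectively. The sums $Q+R$, $P+S$, $P+R$, and $Q+S$ have the integer classes $2$, $4$, $3$, and $3$. By Theorem 5.2 (3) and the table,
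$$Q+R=x,\qquad P+S=2x,\qquad P+R=y,\qquad Q+S=y .$$
Therefore, $3x=P+Q+R+S=2y$, which is a contradiction. ∎

A *numerical semigroup* is a submonoid of $\mathbb Z_{\ge0}$ with finite complement. The next result says that, on any bounded range of integers, real rank zero forces no refinement that was not already there.

**Corollary 6.2.** *Suppose $\Sigma$ is a numerical semigroup, $L\ge1$, and $\Delta$ is as above. There is an algebra $A$ as in Theorem 5.2 (1) and (2) with the following properties.*

1. *$K_0(A)^+\cap\mathbb Z=\Sigma$.*
2. *An equation $a_1+a_2=b_1+b_2$ in $\Sigma$, whose common value is less than $L$, has a refinement in $K_0(A)^+$ if and only if it has one in $\Sigma$.*

*Proof.* We may enlarge $L$ so that $\Sigma$ contains every integer $n\ge L$. Let $\mathsf F$ be the free commutative monoid on a finite set of nonzero generators of $\Sigma$, with the evident degree. Let $N$ be the quotient that identifies elements of the same degree $n\ge L$, and apply Theorem 5.2. Assertion (1) follows from Theorem 5.2 (3).

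Given a refinement in $K_0(A)^+$, lift its four entries to $V(A)$. The row sums $\alpha_i$ and the column sums $\beta_j$ of the lifts have integer classes, so they lie in $N$. The equation $\alpha_1+\alpha_2=\beta_1+\beta_2$ has degree less than $L$, so it holds in $\mathsf F$. Every such equation in a free commutative monoid has a refinement. Taking degrees gives a refinement in $\Sigma$. The converse follows from (1). ∎

**Corollary 6.3.** *There is a simple, stably finite exchange ring $R$ with $K_0(R)\cong\mathbb Q$ whose ordered $K_0$-group does not have Riesz interpolation.*

*Proof.* A unital $C^*$-algebra has real rank zero if and only if it is an exchange ring **[AGOP98**, Theorem 7.2**]**. A simple unital $C^*$-algebra is simple as a ring, and its algebraic and operator $K_0$-groups agree as ordered groups. Apply Theorem 6.1 with $\Delta=\mathbb Q$. ∎

## 7. Notes

**7.1** (Universal Extensions)**.** The unitary case of Theorems 3.1 and 3.2 is a $C^*$-algebraic form of Bergman's theorem on adjoining an isomorphism of projective modules **[Ber74]**. For separated graph algebras, the corresponding question appears in **[AG11]**. Here it serves only as a tool. The plan of adjoining refinements while protecting a submonoid has a precedent for monoids in Wehrung's work **[Weh98]**. ◇

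**7.2** (Pencils and Certificates)**.** Lemma 2.3 is Higman's linearization **[Hig40]**, in the form familiar from universal localization **[Sch85]**. Lemma 2.7 follows a known pattern, in which a separating state is turned into a representation. This pattern underlies the lossless S-procedure of Megretski and Treil **[MT93]** and the Positivstellensatz of Helton and McCullough **[HM04]**. ◇

**7.3** (Finite Dimensional Approximation)**.** The compression and dilation argument in Proposition 4.4 goes back to Choi **[Cho80]** and to Exel and Loring **[EL92]**. ◇

**7.4** (Groups of Rank One)**.** Exotic cones in subgroups of $\mathbb Q$ have been built by successively enlarging denominators in **[Par03, OPP04]**. The aim there is to achieve interpolation. Lemma 5.5 uses large denominators to keep new modules away from the classes where interpolation fails. ◇

## Appendix A. Open Questions

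**Question A.1** (Nuclear Examples)**.** Our algebras are limits of full universal constructions.

- Is there a simple, stably finite, nuclear $C^*$-algebra of real rank zero whose $K_0$ does not have Riesz interpolation? ◇

**Question A.2** (Regular Rings)**.** The certificates in Section 2 depend on positivity and on the norm.

- Does Corollary 6.3 hold with $R$ von Neumann regular? ◇

**Question A.3** (The Range of $K_0$)**.** Theorem 5.2 prescribes the group $K_0(A)$ and the part of $V(A)$ over $\mathbb Z$, but not the whole positive cone.

- Which cones in $\mathbb Q$ occur as $K_0(A)^+$ for a simple, stably finite $C^*$-algebra $A$ of real rank zero? ◇
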